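\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\divisor}{\operatorname{div}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}

\title{A stably rational variety with no rational power}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

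\begin{abstract}
We construct a stably rational complex variety such that none of its
powers and none of its symmetric powers is rational, or even ruled.
The variety is a finite quotient of an algebraic torus whose character
lattice is a stably free module over a quaternion order.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Suppose $X$ is a variety over an algebraically closed field $k$ of
characteristic zero.
Recall that $X$ is \emph{stably rational} if $X \times \A^n$ is rational
for some $n$, and \emph{ruled} if it is birational to $Y \times \PP^1$
for some variety $Y$.
This paper concerns whether copies of $X$ itself can take the place of
the extra variables.

\begin{question} \label{q:main}
If $X$ is stably rational, must some power $X^m$, or some symmetric
power $\Sym^m X$, be rational?
\end{question}

Stably rational varieties that are not rational were first found by
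Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer~\cite{BCSS}.
For symmetric powers, the starting point is a classical
result~\cite{Mattuck}:

\begin{theorem}[Mattuck]
Every symmetric power of a rational variety is rational.
\end{theorem}

Consequently, all the varieties in Question~\ref{q:main} are stably
rational.
Cadorel, Campana and Rousseau~\cite[\S 4.1]{CCR} ask how far rationality
properties can improve on passing to symmetric powers; for example, they
ask whether some symmetric power of a smooth cubic hypersurface is
rational.
Tschinkel and Zhang~\cite{TZ} have since found stably rational smooth
cubic threefolds.
These were used in \cite{GX} to show that an improvement really can
occur:

\begin{theorem}[Gong, Xu]
There is a stably rational complex variety $X$ that is not rational,
such that $\Sym^2 X$ is rational and $X^m$ is rational for all $m \ge 2$.
\end{theorem}

Their example is ruled.
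In fact, Question~\ref{q:main} has a positive answer for every ruled
variety, since $(Y \times \PP^1)^m$ has $m$ free variables with which to
make the factors $Y$ rational, one after another.
In the other direction, no stable birational invariant can help, and one
needs an obstruction that works for all $m$ at once.
Our first theorem answers both parts of the question in the negative:

\begin{theorem} \label{thm:existence}
There is a variety $X$ over $k$, of some dimension $d$, such that
\begin{enumerate}
\item $X \times \A^d$ is rational, and
\item $X^m/\Gamma$ is not ruled, for every $m \ge 1$ and every subgroup
$\Gamma \le S_m$.
\end{enumerate}
In particular, no power and no symmetric power of $X$ is rational.
\end{theorem}

To explain where $X$ comes from, we introduce some terminology that is
treated more fully below.
A finite group $G$ acting on a lattice $M$ also acts on the torus
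$T_M = \Spec k[M]$.
We call $M$ \emph{wide} if, roughly, every sublattice of $M$ has a large
determinant against every non-zero orbit in the dual lattice
(Definition~\ref{def:wide}).

\begin{theorem} \label{thm:irrationality}
Suppose $M$ is a non-zero lattice and $G \le \SL(M)$ is a finite group
containing $-1$.
Assume that $M$ is wide and that $\rank(\gamma-1) \ge 4$ for all
$\gamma \ne 1$ in $G$.
Then $(T_M/G)^m/\Gamma$ is not ruled, for every $m \ge 1$ and every
subgroup $\Gamma \le S_m$.
\end{theorem}

Theorem~\ref{thm:irrationality} reduces the problem to integral
representation theory.
Stable rationality of $T_M/G$ will follow from a condition on the stable
isomorphism class of $M$, while wideness depends on $M$ itself.
Thus we need a severe failure of cancellation.
Swan~\cite{Swan} showed that cancellation fails for generalized
quaternion groups, and the mass formulas of Eichler and
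Vign\'eras~\cite{Vigneras} measure by how much.

The proof of Theorem~\ref{thm:irrationality} is a form of the
Noether--Fano method~\cite{IM}.
The induction over the factors is adapted from Pukhlikov's theorem on
direct products of Fano varieties~\cite{Pukhlikov}; we give it in full
since we also need the quotients by $\Gamma$.
The method has been applied to toric varieties with a finite group
action in \cite{CDK}, where rigidity comes from a large group of
translations.  Our groups contain no translations.
Our example has $d = 2^{102}$, which we have not tried to optimize.
The method says nothing about cubic hypersurfaces.

\smallskip

We finish the introduction with an outline.
Section~\ref{sec:lattices} introduces wide lattices.
In Section~\ref{sec:tori}, we bound the singularities of hypersurfaces
in the corresponding tori.
Section~\ref{sec:irrationality} contains the proof of
Theorem~\ref{thm:irrationality}.
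In Section~\ref{sec:quaternion}, we find a stably free module that is
wide.
Theorem~\ref{thm:existence} is deduced in Section~\ref{sec:existence}.

\section{Wide lattices}
\label{sec:lattices}

In this section, $G$ is a finite group and $M$ is a $G$-lattice of rank
$d \ge 1$.
We write $N = \operatorname{Hom}(M,\Z)$ for the dual lattice and
$\langle u,v \rangle$ for the pairing.
For $v \in N$, let $\conv(Gv)$ be the convex hull of the orbit of $v$ in
$N \otimes \mathbb{R}$.

\begin{definition} \label{def:wide}
The lattice $M$ is \emph{wide} if, for every non-zero $v \in N$ and all
linearly independent $u_1,\ldots,u_j \in M$, there exist
$v_1,\ldots,v_j \in N \cap \conv(Gv)$ such that
\[
\left| \det\left( \langle u_a, v_b \rangle \right) \right| \ge 4^j .
\]
\end{definition}

It is enough to control one vector at a time:

\begin{lemma} \label{lem:criterion}
Suppose there are $\gamma_1,\ldots,\gamma_d \in G$ such that
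\[
\sum_{i=1}^d \langle u, \gamma_i v \rangle^2 \ge 48d
\]
for all non-zero $u \in M$ and $v \in N$.
Then $M$ is wide.
\end{lemma}

\begin{proof}
Fix $v \ne 0$ and embed $M$ in $\Z^d$ by
$u \mapsto (\langle u,\gamma_i v\rangle)_i$.
The vectors $u_1,\ldots,u_j$ span a Euclidean lattice whose non-zero
vectors have length at least $\sqrt{48d}$.
By Minkowski's theorem, its Gram determinant is at least $(48d/j)^j$.
By the Cauchy--Binet formula, the Gram determinant is the sum of the
squares of the $j \times j$ minors of $(\langle u_a,\gamma_i v\rangle)$.
There are $\binom{d}{j} \le (3d/j)^j$ minors, so one of the squares is at
least $16^j$.
\end{proof}

Wideness passes to wreath products.
Given $\Gamma \le S_m$, the group $H = G^m \rtimes \Gamma$ acts on
$M^m$.  It also acts on the summand $M^J$ whenever
$J \subseteq \{1,\ldots,m\}$ is $\Gamma$-stable.

\begin{lemma} \label{lem:wreath}
Suppose $G$ and $M$ satisfy the hypotheses of
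Theorem~\ref{thm:irrationality}, and $J$ is a non-empty $\Gamma$-stable
set.
\begin{enumerate}
\item Every $\gamma \in H$ has determinant $1$ on $M^J$.  If it acts
non-trivially, then $\gamma - 1$ has rank at least $4$ on $M^J$.
\item If $J$ is a single orbit, then $M^J$ is a wide $H$-lattice.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $-1 \in G$, the rank $d$ is even and at least $4$.
Thus permutations of the factors have determinant $1$.
If $\gamma$ moves a factor of $M^J$, then $\gamma-1$ is injective on that
factor.
Otherwise, $\gamma$ acts on each factor by an element of $G$.
This proves (1).

For (2), suppose $v \in N^J$ has a non-zero component $v_0 \in N$.
Average $v$ with the vector obtained by negating all its other
components, and then apply $H$.
We see that $\conv(Hv)$ contains a copy of $\conv(Gv_0)$ in every factor
of $N^J$.

Now let $W$ be the lattice spanned by $u_1,\ldots,u_j$.
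Order the factors, and let $W_b \subseteq M$ be the set of $b$th
components of those elements of $W$ whose earlier components vanish.
Lifting bases of the lattices $W_b$ gives a basis of $W$.
For each $b$, apply Definition~\ref{def:wide} to $v_0$ and the basis of
$W_b$, and place the resulting vectors in the $b$th factor of $N^J$.
The matrix of pairings is block triangular, so its determinant has
absolute value at least $4^j$.
\end{proof}

\section{Hypersurfaces in tori}
\label{sec:tori}

We use the standard terminology for singularities of pairs
(see, e.g., \cite{KM} and \cite[Ch.~9]{Lazarsfeld}).
Let $M$ be a $G$-lattice and let $F$ be a field of characteristic zero.
Elements of $F[M]$ are written $f = \sum f_u x^u$, and $F(M)$ is the
fraction field.
The \emph{support} of $f$ is the set of $u$ with $f_u \ne 0$.
If $x_1,\ldots,x_d$ are the monomials given by a basis of $M$, we put
\[
\omega_M = \frac{dx_1}{x_1} \wedge \cdots \wedge \frac{dx_d}{x_d}.
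\]

\begin{definition}
Let $\mu > 0$.
A non-zero $f \in F[M]$ is \emph{$\mu$-small} if there is a non-zero
$v \in N$ such that $|\langle u - u', \gamma v \rangle| \le 2\mu$ for all
$\gamma \in G$ and all $u,u'$ in the support of $f$.
\end{definition}

The same bound then holds for every vector in $\conv(Gv)$.
The condition is preserved when the support is translated or made
smaller.

\subsection{Log canonical thresholds}

The following is our main estimate.
Counting isolated points of a non-klt locus by Nadel vanishing is a
familiar device in birational rigidity; compare \cite{Zhuang}.

\begin{prop} \label{prop:lct}
Suppose $M$ is wide and $f \in F[M]$ is $\mu$-small.
Then the pair $(\Spec F[M],\, c \divisor f)$ is klt for all rational
numbers $0 \le c < 2/\mu$.
\end{prop}

\begin{proof}
We may assume $F$ is algebraically closed.
Put $T = \Spec F[M]$, and let $v$ be a vector exhibiting that $f$ is
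$\mu$-small.
Suppose the non-klt locus is not empty.
Let $Z$ be an irreducible component of the largest dimension, say $d-j$.

Choose $d-j$ monomials that are algebraically independent on $Z$.
By extending a lexicographic valuation, we find a valuation $\nu$ of
$F(Z)/F$ under which their values are linearly independent.
The value group has rational rank $d-j$, so the kernel $W$ of
$u \mapsto \nu(x^u)$ has rank $j$.
Since $M$ is wide, there are $v_1,\ldots,v_j \in N \cap \conv(Gv)$
defining a map $\rho : M \to \Z^j$ such that $\rho(W)$ has finite index
at least $4^j$.

Let $\psi : \Gm^j \to T$ be the homomorphism dual to $\rho$, and consider
\[
\phi : \Gm^j \times Z \to T, \qquad (y,z) \mapsto \psi(y)^{-1}z .
\]
Extend $\nu$ to $F(Z)(y_1,\ldots,y_j)$, with values in the lexicographic
product of $\Z^j$ and the value group of $\nu$, by sending the $y_i$ to
the standard basis of $\Z^j$.
Then $\phi^\ast x^u$ has value $(-\rho(u),\nu(x^u))$.
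These values are distinct for distinct $u$.
Therefore $\phi$ is dominant, and they form the value group of $F(T)$.
Its index in $\Z^j \times \nu(M)$ is $[\Z^j : \rho(W)]$.
The degree of a field extension is at least its ramification index, so
$\deg \phi \ge 4^j$.

For a general point $t \in T$, let $D \subset (\PP^1)^j$ be the closure of
the divisor of $f(\psi(y)t)$ on $\Gm^j$.
The map $\Gm^j \times T \to T$ given by $(y,t) \mapsto \psi(y)t$ is
smooth.
Multiplier ideals commute with smooth pullback and with restriction to a
general fiber \cite[\S 9.5]{Lazarsfeld}.
Thus, inside $\Gm^j$, the zero set of the multiplier ideal
$\mathcal{J}(cD)$ is the preimage of the non-klt locus under
$y \mapsto \psi(y)t$.
It is finite by the choice of $Z$, and it has at least
$\deg \phi \ge 4^j$ points.

On the other hand, $D$ has degree at most $2\mu$ in each variable, so
$\OO(4,\ldots,4) - cD$ is ample.
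By Nadel vanishing \cite[Theorem 9.4.8]{Lazarsfeld},
\[
H^1\left( (\PP^1)^j, \OO(2,\ldots,2) \otimes \mathcal{J}(cD) \right) = 0 .
\]
Hence the zero set of $\mathcal{J}(cD)$ has at most
$h^0(\OO(2,\ldots,2)) = 3^j$ isolated points, a contradiction.
\end{proof}

\subsection{Valuations}
\label{ssec:valuations}

Let $L$ be a finitely generated extension of $k$.
A \emph{divisorial valuation} $w$ of $L$ is a positive rational multiple
of the order of vanishing along a prime divisor $E$ on a smooth model of
$L$.
It is \emph{normalized} if its value group is $\Z$.
The restriction of $w$ to an intermediate field is trivial or divisorial,
and every extension of $w$ to a finite extension of $L$ is divisorial.

Let $\Omega_w$ be the stalk of $\Omega^1(\log E)$ at the generic point of
$E$.
For a rational $p$-form $\eta$, let $w(\eta)$ be the least value of $w$
on the coordinates of $\eta$ in a basis of $\bigwedge^p \Omega_w$.
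For the trivial valuation, we put $w(\eta)=0$ when $\eta \ne 0$.
For a non-zero finite-dimensional $k$-subspace $V \subset L$, we write
$w(V)$ for the least value of $w$ on $V$.
We need the following standard facts.
\begin{enumerate}
\item[(V1)] If $\eta$ is a form on a subfield $F$ containing $k$, then
$w(\eta) \ge (w|_F)(\eta)$, with equality when $L/F$ is finite.
\item[(V2)] Suppose $w$ has a center on a smooth model $Y$, that $Y_0$ is
a smooth or empty divisor, and that $\eta$ generates $\OO(K_Y+Y_0)$.
Then $w(\eta)$ is the log discrepancy of $w$ for $(Y,Y_0)$.
Thus $w(\eta) \ge c\,w(f)$ if $(Y,Y_0 + c\divisor f)$ is log canonical
near the center.
\item[(V3)] In (V2), if $Y_0$ is empty and $w$ is normalized, then
$w(\eta)$ is at least the codimension of the center.
\end{enumerate}

\begin{prop} \label{prop:relative}
Suppose $M$ is wide and $F/k$ is finitely generated, with a non-zero form
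$\omega_F$ of top degree.
Let $w$ be a divisorial valuation of $F(M)$ and put
\[
A = w(\omega_F \wedge \omega_M) - (w|_F)(\omega_F).
\]
Then $A \ge 0$, and every $\mu$-small $f \in F[M]$ satisfies
\[
w(f) \le \min_u w(f_u x^u) + \frac{\mu}{2} A .
\]
\end{prop}

\begin{proof}
Note that $A$ does not depend on the choice of $\omega_F$.

First, suppose $w|_F$ is non-trivial.
By (V1), we may replace $F$ with a finite extension, so we may assume
that there is a homomorphism $t : M \to F^\times$ with $w(t(u))=w(x^u)$.
Replacing $x^u$ with $x^u/t(u)$ changes neither the support of $f$, nor
its terms, nor $\omega_F \wedge \omega_M$.
After also scaling $f$, we have $w(x^u)=0$ for all $u$, and
$\min_u w(f_u) = 0$.

Choose a smooth model $B$ of $F$ with a smooth divisor $B_0$ defining
$w|_F$.
We may assume that the $f_u$ are regular on $B$ and that $\omega_F$
generates $\OO(K_B+B_0)$.
Put $Y = B \times T_M$ and $Y_0 = B_0 \times T_M$.
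Then $w$ has a center in $Y_0$ that dominates $B_0$.
The restriction of $f$ to $Y_0$ is a $\mu$-small element of $k(B_0)[M]$.
Fix $c < 2/\mu$.
By Proposition~\ref{prop:lct}, the pair $(Y_0, c\divisor f|_{Y_0})$ is
klt after shrinking $B$.
By inversion of adjunction \cite[Theorem 5.50]{KM}, the pair
$(Y, Y_0 + c \divisor f)$ is log canonical near $Y_0$.
Now (V2) gives $c\,w(f) \le A$.
Taking $c=0$ and letting $c$ tend to $2/\mu$ gives the two claims.

Next, suppose $w|_F$ is trivial.
If $w(x^u)=0$ for all $u$, then $w$ has a center on $\Spec F[M]$ and we
apply Proposition~\ref{prop:lct} and (V2) directly.
Otherwise, choose coordinates with $w(x_1)>0$ and
$w(x_2)=\cdots=w(x_d)=0$.
Put
\[
Y = \Spec F[x_1,x_2^{\pm 1},\ldots,x_d^{\pm 1}], \qquad Y_0 = \{x_1=0\}.
\]
After multiplying by a power of $x_1$, the function $f$ is regular on $Y$
and non-zero on $Y_0$, and $\min_u w(f_ux^u)=0$.
Its restriction to $Y_0$, viewed in $F[M]$, is $\mu$-small and does not
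involve $x_1$.
Thus $(Y_0, c\divisor f|_{Y_0})$ is klt for $c<2/\mu$, and we conclude as
before.
\end{proof}

\subsection{Ramification}

To pass to quotients, we use the computation behind the Reid--Tai
criterion~\cite{Reid}.

\begin{lemma} \label{lem:age}
Let $w$ be a normalized divisorial valuation of $k(M)$.
Suppose $\gamma \in \GL(M)$ has finite order $e$, fixes $w$, and acts
trivially on the residue field.
Then
\[
w(\omega_M) \ge \frac{e}{2} \rank(\gamma - 1).
\]
\end{lemma}

\begin{proof}
There is a uniformizer $\pi$ with $\gamma\pi = \zeta\pi$, where $\zeta$
is a primitive $e$th root of unity.
A transcendence basis of the residue field lifts to $\gamma$-invariant
elements $y_2,\ldots,y_d$.
The forms $d\pi/\pi, dy_2,\ldots,dy_d$ are an invariant basis of
$\Omega_w$.
Thus $\gamma$ acts on $\pi^a\Omega_w/\pi^{a+1}\Omega_w$ by $\zeta^a$.

The forms $dx^u/x^u$ span a copy of $M \otimes k$ inside $\Omega_w$.
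Choose a basis of eigenvectors $\eta_i$, with eigenvalues $\zeta^{a_i}$
where $0 \le a_i < e$.
Then $w(\eta_i) \ge a_i$, and so $w(\omega_M) \ge \sum a_i$.
The eigenvalues of an integer matrix of finite order are permuted by
inversion, so the non-zero $a_i$ have average $e/2$.
\end{proof}

\section{Proof of the Irrationality Theorem}
\label{sec:irrationality}

We now prove Theorem~\ref{thm:irrationality}.
Put $H = G^m \rtimes \Gamma$ and $L = k(M^m)$.
The function field of $(T_M/G)^m/\Gamma$ is $K = L^H$.
Assume, for a contradiction, that $K = K'(s)$ with $s$ transcendental
over $K' \supseteq k$.

\subsection{An invariant linear system}

Let $U_0 \subset K$ be the $k$-span of $1$, $s$ and a finite set of
generators of $K'/k$.
Choose $f_0$ so that $f_0U_0$ is contained in $k[M^m]$ and its elements
have no common prime factor.
Such an $f_0$ is unique up to a unit.
Thus each $\gamma \in H$ multiplies $f_0$ by some $cx^u$ with
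$c \in k^\times$.
If $\iota \in H$ is the element acting as $-1$ on $M^m$, then $\gamma$
multiplies $\iota f_0$ by $cx^{-u}$.
It follows that some power of $f_1 = f_0 \cdot \iota f_0$ lies in $K$.

Let $U$ be the span of all products of two elements of $U_0$, and put
$V = f_1U$.
This is an $H$-stable subspace of $k[M^m]$.
It is spanned by the products of $f_0U_0$ with $\iota(f_0U_0)$, so its
elements have no common prime factor.

Each closed point of the curve $C = \PP^1_{K'}$ gives a normalized
divisorial valuation $w$ of $K$.
We extend it to $L$ in any way, and write $\deg w$ for the degree of the
point.
We have $w(U)=-2$ at infinity and $w(U)=0$ elsewhere.
Since principal divisors have degree zero,
\begin{equation} \label{eq:height}
\sum_w w(V) \deg w = -2 .
\end{equation}

Write $M^m = M_1 \oplus \cdots \oplus M_r$ according to the orbits of
$\Gamma$, and let $N_i$ be the dual of $M_i$.
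Each $M_i$ is wide by Lemma~\ref{lem:wreath}.
Let $\Sigma_i$ be the projection to $M_i$ of the union of the supports of
the elements of $V$.
This is a finite $H$-stable set; in particular, $\Sigma_i = -\Sigma_i$.
It is not $\{0\}$, since the ratios of elements of $V$ generate $K$ and
$L/K$ is finite.
Define
\[
h_i(v) = \max_{u \in \Sigma_i} \langle u,v \rangle,
\qquad
\mu_i = \min_{0 \ne v \in N_i} h_i(v).
\]
The function $h_i$ is convex, $H$-invariant and integer valued on $N_i$.
The case $j=1$ of Definition~\ref{def:wide} shows that $\mu_i \ge 4$.
We number the orbits so that
\[
\mu_1 \ge \mu_2 \ge \cdots \ge \mu_r \ge 4,
\]
and we put $\mu_{r+1}=0$.

Let $R_i = k[M_1 \oplus \cdots \oplus M_i]$, with fraction field $L_i$,
and let $\omega_i = \omega_{M_1} \wedge \cdots \wedge \omega_{M_i}$.
Starting from $V_r = V$, let $V_{i-1} \subset R_{i-1}$ be the $k$-span of
the coefficients of the elements of $V_i \subset R_{i-1}[M_i]$.
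Thus $V_0 = k$.
The elements of $V_i$ have no common prime factor, and $V_i$ is stable
under the element $\iota_i \in H$ that acts as $-1$ on $M_i$ and
trivially on the other summands.
Viewed in $L_{i-1}[M_i]$, their supports have union $\Sigma_i$, so the
non-zero ones are $\mu_i$-small.

\subsection{The inequality at one valuation}

Fix a valuation $w$ as above, and let $w_i$ be its restriction to $L_i$.
Define
\[
a_i(w) =
\begin{cases}
w_i(\omega_i) - 1 & \text{if $w_i$ is non-trivial,}\\
0 & \text{if $w_i$ is trivial.}
\end{cases}
\]

\begin{lemma} \label{lem:step}
For $1 \le i \le r$, we have
\[
w(V_i) - w(V_{i-1}) \le \mu_i\left( a_i(w) - a_{i-1}(w) \right).
\]
\end{lemma}

\begin{proof}
If $w_i$ is trivial, then both sides vanish.

Suppose $w_{i-1}$ is non-trivial.
Choose $f = \sum_{u \in M_i} f_ux^u$ in $V_i$ with a coefficient
satisfying $w(f_u) = w(V_{i-1})$.
Replacing $f$ with $\iota_i f$ if necessary, we may assume that
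$w(x^u) \le 0$.
Apply Proposition~\ref{prop:relative} with $F=L_{i-1}$.
Here $A = a_i(w)-a_{i-1}(w) \ge 0$, and we obtain
\[
w(V_i) \le w(f) \le w(V_{i-1}) + \tfrac{1}{2}\mu_i A
\le w(V_{i-1}) + \mu_i A .
\]

Finally, suppose $w_{i-1}$ is trivial and $w_i$ is not.
Then $w(V_{i-1}) = a_{i-1}(w) = 0$.
Write $w_i = \lambda w'$ with $w'$ normalized, and put
$A' = w'(\omega_i)$, a non-negative integer.
Let $e$ be the ramification index of $w'$ over $L_i^H$.
Since $L_i^H \subseteq K$ and $w$ is integer valued on $K$, we have
$\lambda e \ge 1$.
It therefore suffices to prove that
\begin{equation} \label{eq:horizontal}
w'(V_i) \le \mu_i (A' - e).
\end{equation}

Define $v \in N_i$ by $\langle u,v \rangle = w'(x^u)$.
Some $u \in \Sigma_i$ has $\langle u,v\rangle = -h_i(v)$, so
Proposition~\ref{prop:relative} gives
\begin{equation} \label{eq:estimate}
w'(V_i) \le -h_i(v) + \tfrac{1}{2}\mu_i A' .
\end{equation}
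This implies \eqref{eq:horizontal} when $A' \ge 2e$.
The inertia group of $w'$ in $L_i/L_i^H$ is cyclic of order $e$.
Thus, by Lemmas~\ref{lem:wreath} and~\ref{lem:age}, we have $A' \ge 2e$
whenever $e > 1$.

We are left with $e=1$ and $A' \le 1$.
If $v \ne 0$, then $h_i(v) \ge \mu_i$ and \eqref{eq:estimate} again
implies \eqref{eq:horizontal}.
If $v=0$, then $w'$ has a center on $\Spec R_i$.
By (V3), the center is a divisor and $A'=1$.
The elements of $V_i$ have no common prime factor, so both sides of
\eqref{eq:horizontal} are zero.
\end{proof}

\subsection{Summing over the curve}

By Lemma~\ref{lem:wreath}, the form $\omega_i$ is $H$-invariant.
Hence it descends to $L_i^H \subseteq K$, and defines a non-zero rational
section of an exterior power of the vector bundle
\[
\Omega^1_{C/k} \cong \OO_C^{\oplus (md-1)} \oplus \OO_C(-2).
\]
Let $b_i(w)$ be the order of vanishing of this section at the point $w$.
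Every line subbundle of such an exterior power has degree at most $0$,
and the top exterior power has degree $-2$.
Therefore
\begin{equation} \label{eq:degrees}
\sum_w b_i(w)\deg w \le 0 \quad\text{for all $i$,}
\qquad
\sum_w b_r(w)\deg w = -2 .
\end{equation}

We claim that $a_i(w) \le b_i(w)$.
If $w_i$ is trivial, then $L_i^H$ lies in the local ring of $w$, so
$\omega_i$ is regular there.
Otherwise, the claim follows from (V1), since a logarithmic form has at
most a simple pole.

Adding up the inequalities of Lemma~\ref{lem:step}, and using that
$\mu_i \ge \mu_{i+1}$, we find
\[
w(V) \le \sum_{i=1}^r (\mu_i - \mu_{i+1})\, a_i(w)
\le \sum_{i=1}^r (\mu_i - \mu_{i+1})\, b_i(w).
\]
Multiply by $\deg w$ and sum over $w$.
By \eqref{eq:height} and \eqref{eq:degrees}, we obtain
\[
-2 \le -2\mu_r \le -8 .
\]
This contradiction proves Theorem~\ref{thm:irrationality}. \qed

\section{Stably free modules over quaternion orders}
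\label{sec:quaternion}

Our reference for quaternion algebras is \cite{Voight}.
Put $g = 2^{100}$ and $d = 4g$.
Let $\zeta$ be a primitive $4g$th root of unity.
In this section, $F$ denotes the totally real field
$\Q(\zeta+\zeta^{-1})$, which has degree $g$ and discriminant
$d_F = 2^{g-1}g^g$.
Consider the totally definite quaternion $F$-algebra
\[
D = \Q(\zeta) \oplus \Q(\zeta)\tau, \qquad
\tau^2=-1, \quad \tau\zeta = \zeta^{-1}\tau .
\]
The elements $\zeta$ and $\tau$ generate a generalized quaternion group
$G \subset D^\times$ of order $2d$.
Its $\Z$-span is the order $\Lambda = \Z[\zeta] \oplus \Z[\zeta]\tau$.
Any set of representatives $\gamma_1,\ldots,\gamma_d$ of $G/\{\pm 1\}$ is
a $\Z$-basis of $\Lambda$, which $G$ permutes up to sign.

Fix a maximal order $\OO \supseteq \Lambda$.
For a finite id\`ele $\alpha$ of $D$, we write $\Lambda\alpha$ and
$\OO\alpha$ for the lattices in $D$ with completions $\Lambda_p\alpha_p$
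and $\OO_p\alpha_p$.
Let $\widehat{D}^1$ be the group of finite id\`eles of reduced norm $1$.
The following is well known.

\begin{lemma} \label{lem:stably_free}
If $\alpha \in \widehat{D}^1$, then
$\Lambda\alpha \oplus \Lambda \cong \Lambda \oplus \Lambda$ as left
$\Lambda$-modules.
\end{lemma}

\begin{proof}
The group $\SL_2(D)$ of matrices of reduced norm $1$ is simply connected,
almost simple, and not compact at the real places.
By strong approximation \cite[Theorem 7.12]{PR}, we can write
$\operatorname{diag}(\alpha,1) = \kappa\delta$ with
$\kappa \in \prod_p \GL_2(\Lambda_p)$ and $\delta \in \SL_2(D)$.
Then $\Lambda\alpha \oplus \Lambda = (\Lambda \oplus \Lambda)\delta$.
\end{proof}

\subsection{Counting ideal classes}

We use two classical formulas.

First, consider the classes of left $\OO$-ideals whose reduced norm is
trivial in the narrow class group of $F$.
By the Hasse--Schilling norm theorem, these are exactly the classes of
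the ideals $\OO\alpha$ with $\alpha \in \widehat{D}^1$.
Weight each class by $1/[\OO'^\times : \OO_F^\times]$, where $\OO'$ is its
right order.
By Eichler's mass formula, as refined by Vign\'eras~\cite{Vigneras}
(see also \cite{SV}), the total weight is
\[
\frac{2\,\zeta_F(2)\, d_F^{3/2}}{(2\pi)^{2g}} \cdot \frac{h_F}{h_F^+}
\cdot \prod_{\mathfrak{p}} (N\mathfrak{p}-1).
\]
Here $h_F$ and $h_F^+$ are the class number and narrow class number, and
the product is over the finite primes ramified in $D$.
Since $h_F^+ \le 2^g h_F$, the number of such classes is at least
\begin{equation} \label{eq:many}
g^{3g/2} (8\pi^2)^{-g}.
\end{equation}

Second, the sum of $[\OO:J]^{-z}$ over the non-zero left ideals
$J \subseteq \OO$ is $\zeta_F(2z)\zeta_F(2z-1)$, with the Euler factors of
the second term at the ramified primes omitted \cite[Ch.~26]{Voight}.
At $z = 5/4$, this is at most
$\zeta_\Q(5/2)^g\zeta_\Q(3/2)^g < 4^g$.
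Thus, for any $B \ge 1$, the number of left ideals of index at most $B$
in $\OO$ is at most
\begin{equation} \label{eq:few}
4^g B^{5/4}.
\end{equation}
The same bound holds for right ideals.

\begin{lemma} \label{lem:far}
Put $B = g^{9g/8}$.
There exists $\alpha \in \widehat{D}^1$ such that $I = \OO\alpha$
satisfies
\begin{enumerate}
\item $[\OO : Iy] > B$ for all $y \in D^\times$ with $Iy \subseteq \OO$,
and
\item $[I : \OO u] > B$ for all non-zero $u \in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails, then the class of $I$ contains a left ideal of index at
most $B$ in $\OO$.
If (2) fails, then $Iu^{-1}$ contains $\OO$ with index at most $B$.
Its inverse is then a right ideal of the same index in $\OO$, and this
right ideal determines the class of $I$.
By \eqref{eq:few}, at most $2 \cdot 4^g g^{45g/32}$ classes fail one of
the conditions.
This is less than \eqref{eq:many}, because $g^{3/32} > 64\pi^2$.
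\end{proof}

\subsection{A wide stably free module}

\begin{prop} \label{prop:wide}
With $\alpha$ as in Lemma~\ref{lem:far}, the $G$-lattice
$M = \Lambda\alpha$ is wide.
\end{prop}

\begin{proof}
Let $u \in M$ and $v \in N$ be non-zero.
The map
\[
M \to \Lambda, \qquad
u' \mapsto \sum_{i=1}^d \langle u', \gamma_i v \rangle \gamma_i
\]
is independent of the choice of representatives $\gamma_i$.
It is therefore $G$-equivariant, and it is not zero.
Thus it is right multiplication by some $y \in D^\times$.
Since $I = \OO M$, we have $Iy \subseteq \OO$.
By Lemma~\ref{lem:far},
\[
[\OO : \OO uy] = [\OO : Iy]\,[I : \OO u] > B^2 .
\]

This index is the absolute value of the determinant of right
multiplication by $uy$ on the $\Q$-vector space $D$.
In the basis $\gamma_1,\ldots,\gamma_d$, each row of the matrix of that
map is a signed permutation of the vector
$(\langle u,\gamma_i v\rangle)_i$.
Hadamard's inequality now gives
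\[
\sum_{i=1}^d \langle u,\gamma_i v \rangle^2 \ge B^{4/d} = g^{9/8}
\ge 192g = 48d .
\]
The result follows from Lemma~\ref{lem:criterion}.
\end{proof}

\section{Proof of the Existence Theorem}
\label{sec:existence}

We keep the notation of Section~\ref{sec:quaternion}.
We will use the no-name lemma (see, e.g., \cite{CS}):
if $G$ acts faithfully on a variety $Y$ and linearly on $\A^n$, then
$(Y \times \A^n)/G$ is birational to $(Y/G) \times \A^n$.

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Let $M$ be the lattice from Proposition~\ref{prop:wide} and put
$X = T_M/G$.

The group $G$ contains $-1$.
Left multiplication by an element of $D^\times$ has positive determinant,
so $G \le \SL(M)$.
Since $D$ is a division algebra, $\gamma-1$ has rank $d$ for every
$\gamma \ne 1$.
Thus Theorem~\ref{thm:irrationality} applies, which proves (2).

It remains to prove (1).
Let $x_1,\ldots,x_d$ be the coordinates on $T_\Lambda$ given by
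$\gamma_1,\ldots,\gamma_d$.
The group $G$ permutes them up to inversion, so it permutes the functions
$(1-x_i)/(1+x_i)$ up to sign.
Hence $T_\Lambda$ is equivariantly birational to the linear
representation $W$ dual to $\Lambda \otimes k$.
By Lemma~\ref{lem:stably_free}, there is an equivariant isomorphism
$T_M \times T_\Lambda \cong T_\Lambda \times T_\Lambda$.
The no-name lemma gives birational equivalences
\[
X \times \A^d \sim (T_M \times W)/G \sim (W \oplus W)/G .
\]
Since $\Lambda \otimes k$ is a product of $2 \times 2$ matrix algebras,
into each of which $D$ embeds, $W$ has a faithful summand $W_0$ of
dimension $2$.
By the no-name lemma again, $(W \oplus W)/G$ is birational to
$(W_0/G) \times \A^{2d-2}$.
The surface $W_0/G$ is unirational, so it is rational by Castelnuovo's
theorem.
\end{proof}

By induction on $m$, the variety $X^m \times \A^d$ is rational for every
$m$.
Thus the powers of $X$ are non-ruled varieties of unbounded dimension,
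all of which become rational after adjoining the same number of
variables.

\end{document}
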